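# A mass formula for wild Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-Archimedean local field whose residue field has $q$ elements and characteristic $p$. Let $H$ be a connected semisimple complex group, with Weyl group of degrees $d_1,\dots,d_\ell$. The adjoint Swan exponent attaches an integer $e(\phi)$ to the restriction $\phi$ of a Langlands parameter to wild inertia. It is non-negative by the Tame Multiplicity Theorem. If $p$ is not a torsion prime for $H$, we show that the sum of $q^{e(\phi)}$, over all $\phi$ of depth at most $r$, is $q^{\lfloor d_1r\rfloor+\dots+\lfloor d_\ell r\rfloor}$. This gives a numerical local Langlands correspondence for split semisimple groups: the conjectured formula for Plancherel measure, in terms of adjoint $\gamma$-factors, gives the correct total measure to the generic spectrum of each depth.

**Contents**

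1. Introduction
2. Group-theoretic preliminaries
3. The measure of a wild parameter
4. Generic representations of bounded depth
5. Certain classical groups
6. Proof of the main theorem

## 1. Introduction

**1.1.** Let $F$ be a non-Archimedean local field, of any characteristic, with residue field $k$ of $q$ elements and characteristic $p$. Let $\mathcal W\supset\mathcal I\supset\mathcal P$ be its Weil, inertia and wild inertia groups. Write $\mathcal I^r$ for the upper ramification groups and $\mathcal I^{r+}$ for the closure of $\bigcup_{s>r}\mathcal I^s$.

Let $H$ be a connected semisimple complex group of rank $\ell$, and let $d_1,\dots,d_\ell$ be the degrees of its Weyl group. A *wild parameter* is an $H$-conjugacy class of homomorphisms $\phi:\mathcal P\to H$ that extend to smooth homomorphisms $\tilde\phi:\mathcal W\to H$. Its *depth* is the least $r\ge0$ for which $\phi(\mathcal I^{r+})=1$. Let $\operatorname{sw}(\phi)$ be the Swan exponent of $\operatorname{Ad}\circ\tilde\phi$, and $\operatorname{rk}(\phi)$ the rank of the centralizer of $\tilde\phi(\mathcal I)$. Neither depends on the choice of $\tilde\phi$ (see 2.1). Put
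$$e(\phi)=\tfrac12\big(\operatorname{sw}(\phi)+\operatorname{rk}(\phi)-\ell\big).$$

When $\operatorname{rk}(\phi)=0$, the inequality $e(\phi)\ge0$ is the one conjectured by Gross and Reeder [10] and studied further in [20]. In all cases, it follows from the Tame Multiplicity Theorem of Bushnell and Henniart [4]. Indeed, let $\mathfrak h=\operatorname{Lie}H$ and let $\varSigma$ be a complement of $\phi(\mathcal P)$ in $\tilde\phi(\mathcal I)$. That theorem gives
$$\operatorname{sw}(\phi)\ge\dim\mathfrak h^\varSigma-\dim\mathfrak h^{\mathcal I}\ge \ell-\operatorname{rk}(\phi).$$

We show that the numbers $e(\phi)$ satisfy an exact identity. Recall that the *torsion primes* of $H$ are the prime divisors of $|\pi_1(H)|$, together with

- $2$, if $H$ has a factor of type $B_n$ ($n\ge3$), $D_n$ ($n\ge4$) or $G_2$;
- $2$ and $3$, if it has a factor of type $F_4$, $E_6$ or $E_7$;
- $2$, $3$ and $5$, if it has a factor of type $E_8$.

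**Mass Formula.** *Suppose that $p$ is not a torsion prime for $H$. For every real $r\ge0$,*
$$\sum_{\operatorname{depth}(\phi)\le r}q^{e(\phi)}=q^{\lfloor d_1r\rfloor+\dots+\lfloor d_\ell r\rfloor}.\tag{1.1.1}$$

Gross and Reeder were led to their inequality by the formal degree conjecture of Hiraga, Ichino and Ikeda [12], and (1.1.1) is an integrated form of that conjecture. Let $G$ be the split group over $F$ with dual group $H$. Let $\mu_G$ be the Plancherel measure of $G(F)$, normalized as in 4.2, and fix a generic character as in 4.1. The adjoint $\gamma$-factor defines a measure $\mu_H$ on the set of bounded Langlands parameters (3.1). A discrete parameter $\varphi$ has measure $|\gamma(0,\operatorname{Ad}\circ\varphi)|/|Z_H(\varphi)|$. Conjecturally, the generic tempered representations correspond bijectively to the bounded parameters, with $\mu_G$ going to $\mu_H$.

**Numerical Correspondence.** *If $p$ is not a torsion prime for $H$ then, for every $r\ge0$,*
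$$\mu_G\{\text{generic tempered }\pi\text{ of depth}\le r\}=\mu_H\{\text{bounded }\varphi\text{ of depth}\le r\}.\tag{1.1.2}$$

*Remarks.* Keep the hypothesis on $p$.

1. The two sides of (1.1.1) jump at the same values of $r$. So the depths of parameters are exactly the non-negative elements of $\bigcup_i d_i^{-1}\mathbb Z$. This is a Hasse–Arf theorem for $H$.
2. Let $\pi\mapsto\varphi_\pi$ be a measurable map from generic tempered representations to bounded parameters. Suppose that it does not increase depth, and that the image of $\mu_G$ is *at most* $\mu_H$. By (1.1.2), that image equals $\mu_H$. Hence every discrete parameter is attained, and depth is preserved almost everywhere.
3. The hypothesis on $p$ cannot be dropped: see 6.3.

**1.2.** The model for (1.1.2) is Henniart's numerical correspondence for $\mathrm{GL}_n$ [11]. The model for (1.1.1) is Serre's mass formula [22], which was extended to certain finite Galois groups by Bhargava [2] and Kedlaya [16].

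If $p$ does not divide the order of the Weyl group, a wild parameter takes its values in a torus. There is then an explicit theory on both sides of the correspondence: see, for instance, [14] and [5]. For smaller $p$ that theory is not available. Take $H=E_8$ and $p=7$. According to (1.1.1), the wild parameters of depth $1/14$ contribute $q^6-q^5$, and none of them has abelian image. We do not classify such parameters. Nor do we construct a correspondence, or prove the formal degree conjecture for individual representations.

We sort the parameters of depth at most $r$ by their restriction $X$ to $\mathcal I^r$. This "leading term" is a point of $\mathfrak t/W$, where $\mathfrak t$ is a Cartan subalgebra in characteristic $p$. Similar invariants occur in work of Chen, DeBacker and Tsai. We determine which leading terms occur, and show that *they all carry the same mass*.

If $X$ is not central, we pass to its centralizer and use an argument modelled on Springer's theory of regular elements [23]. The difficulty lies with central $X$ when $p$ divides the denominator of $r$, since no twist by a character can then remove $X$. Because $p$ is not a torsion prime, this difficulty is confined to linear, unitary and symplectic groups.

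For those groups, $\mu_H$ is known to be the Plancherel measure of $\mathrm{GL}_n$ or of one of its homogeneous spaces. The unitary case is due to Beuzart-Plessis [1] and the symplectic case to Duhamel [8]. We evaluate their formulas on an idempotent which isolates the generic representations of depth at most $r$. We use the Langlands correspondence for $\mathrm{GL}_n$ throughout that calculation.

**1.3.** Section 2 introduces leading terms and describes the passage to a centralizer. In section 3, we compute the measure of the set of parameters with a given wild restriction. Section 4 constructs the idempotent and evaluates the left side of (1.1.2). Section 5 treats the classical groups. In section 6, we prove a refinement of (1.1.1) for reductive groups with a tame Galois action, and deduce the main results.

## 2. Group-theoretic preliminaries

Let $v$ be the valuation on a separable closure $\bar F$ such that $v(F^\times)=\mathbb Z$, and let $\bar k$ be the residue field of $\bar F$. Put $\varGamma=\mathcal W/\mathcal P$. Fix a topological generator $\sigma$ of $\mathcal I/\mathcal P$ and a Frobenius element $\mathrm{Fr}\in\varGamma$, with $\mathrm{Fr}\,\sigma\,\mathrm{Fr}^{-1}=\sigma^q$.

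**2.1.** The induction needs a wider class of groups. A *tame group* is a connected reductive complex group $H$ on which $\varGamma$ acts through a finite quotient, preserving a pinning. We write $H'$ for its derived group and $D=H/H'$. Its torsion primes are those of $H'$.

A *wild parameter* of $H$ is a $\varGamma$-stable conjugacy class of smooth homomorphisms $\phi:\mathcal P\to H$. We show in 3.3 that $\phi$ then extends to a homomorphism $\mathcal W\to H\rtimes\mathcal W$ over $\mathcal W$. The definition therefore agrees with that of 1.1.

Let $Z$ be the centralizer of $\phi$ in $H$. The group $\pi_0(Z)$ is a $p$-group ([13], Proposition A.4). Let $\mathcal E$ be the normalizer in $H\rtimes\mathcal W$ of the graph of $\phi$, taken modulo that graph. It is an extension of $\varGamma$ by $Z$, and extensions of $\phi$ correspond to its continuous splittings.

In particular, an extension of $\phi$ to $\mathcal I$ is given by an element $s\in\mathcal E$ above $\sigma$. By the Schur–Zassenhaus theorem, the coset $Z^\circ s$ is unique up to $Z$-conjugacy. The rank of the $Z^\circ$-centralizer of $s$ depends only on this coset, so $\operatorname{rk}(\phi)$ is well defined. A Swan exponent depends only on the restriction to $\mathcal P$, so $\operatorname{sw}(\phi)$ is well defined too.

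The *mass* of $\phi$ is
$$m(\phi)=q^{(\operatorname{sw}(\phi)+\operatorname{rk}(\phi))/2}.$$
The mass of a set of wild parameters is the sum of their masses.

**2.2.** For rational $r$, let $L_r$ be the $\bar k$-line $\{a\in\bar F: v(a)\ge-r\}/\{a:v(a)>-r\}$. For $r>0$, the group $\mathcal I^r/\mathcal I^{r+}$ has exponent $p$ and is central in $\mathcal P/\mathcal I^{r+}$. Its character group is $\mathcal W$-equivariantly isomorphic to $L_r$ ([7], §4). By class field theory over the tame extensions of $F$, all of these characters extend to $\mathcal P$ if $r\in\mathbb Z_{(p)}$. Otherwise only the trivial one does.

Let $T$ be the maximal torus in the pinning of $H$, let $W$ be the Weyl group, and put $\mathfrak t=X_*(T)\otimes\bar k$.

**Hypothesis.** *In 2.2 and 2.3, the prime $p$ is odd and is not a torsion prime for $H$.* Everything in 2.2 also applies to $H=\mathrm{GL}_n$ when $p=2$.

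We use two standard consequences.

- Every elementary abelian $p$-subgroup of $H$ is conjugate into $T$. Its centralizer is connected and does not have $p$ as a torsion prime [24].
- The ring $\bar k[\mathfrak t]^W$ is polynomial, on homogeneous generators $f_i$ of the usual degrees $d_i$. It is the reduction of the ring of invariants over $\mathbb Z_{(p)}$ [6b].

If $\phi$ has depth at most $r$, its restriction to $\mathcal I^r$ is therefore given by a $W$-orbit in $\mathfrak t\otimes L_r$. We call this orbit the *leading term* of $\phi$ at level $r$. It is $\varGamma$-stable, and it is zero exactly when the depth is less than $r$.

**Definition.** An element $X\in\mathfrak t\otimes L_r$ is *admissible* if its $W$-orbit is $\varGamma$-stable and $f(X)=0$ for every homogeneous invariant $f$ with $r\deg f\notin\mathbb Z_{(p)}$.

Choose the $f_i$ to be eigenvectors for $\mathcal I$. Define $\epsilon_i\in\mathbb Z_{(p)}/\mathbb Z$ by requiring $\mathcal I$ to act on $f_i$ as it does on $L_{\epsilon_i}$. Writing $\{\cdot\}$ for the fractional part, set
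$$N_H(r)=\#\{i: d_ir\equiv\epsilon_i \bmod\mathbb Z\},\qquad A_H(r)=\sum_i\big(d_ir-\tfrac12+\{\epsilon_i-d_ir\}\big).$$

**Lemma.** *There are $q^{N_H(r)}$ admissible orbits at level $r$. Moreover,*
$$A_H(r)=\tfrac12\dim T^{\mathcal I}+\sum_{0<s<r}N_H(s).\tag{2.2.1}$$

*Proof.* Stability under $\mathcal I$, together with the vanishing condition, says that $f_i(X)=0$ unless $d_ir\equiv\epsilon_i$. This defines the spectrum of a graded polynomial ring in $N_H(r)$ variables. Frobenius gives the ring a graded $k$-structure, which is again polynomial. The first assertion follows.

In characteristic zero, a pinned automorphism fixes a regular vector of the Cartan subalgebra. The quotient map by $W$ is étale there, so the $\epsilon_i$ are the characters of $\mathcal I$ on $X^*(T)\otimes\bar k$. Hence $\dim T^{\mathcal I}$ of them are zero, and the family is stable under $\epsilon\mapsto-\epsilon$.

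Take $0\le\epsilon_i<1$. The $i$-th term of $A_H(r)$ exceeds $\#\{s:0<s<r,\ d_is\equiv\epsilon_i\}$ by $\frac12$ if $\epsilon_i=0$, and by $\epsilon_i-\frac12$ otherwise. The latter quantities sum to zero. ∎

**2.3.** Let $X\in\mathfrak t\otimes L_r$ have $\varGamma$-stable orbit. View it as a homomorphism $\mathcal I^r\to T$, and let $M$ be its centralizer. Since $M$ is connected, its Weyl group $W_M$ is the stabilizer of $X$ in $W$.

For $\gamma\in\varGamma$, there is a unique $w_\gamma\in W$ such that $w_\gamma\gamma$ fixes $X$ and preserves the positive roots of $M$. The resulting action on the based root datum makes $M$ a tame group.

**Proposition.**

1. *The wild parameters of $H$ with leading term $X$ correspond bijectively to those of $M$. In passing from $M$ to $H$, mass is multiplied by $q^{r\dim(H/M)/2}$.*
2. *The element $X$ is admissible for $H$ if and only if it is admissible for $M$. In that case,*
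$$A_H(r)=A_M(r)+\tfrac r2\dim(H/M).$$

*Proof.* A class with leading term $X$ has a representative $\phi$ equal to $X$ on $\mathcal I^r$, unique up to $M$-conjugacy. Since $\phi(\mathcal I^r)$ is central in $\phi(\mathcal P)$, this representative takes its values in $M$. Its $H$-class is fixed by $\gamma$ exactly when its $M$-class is fixed by $w_\gamma\gamma$. Its centralizer lies in $M$, and $\operatorname{rk}(\phi)$ is the same for both groups. Every slope of $\operatorname{Lie}H/\operatorname{Lie}M$ is $r$. This proves (1).

For (2), take a sufficiently divisible integer $b$ and consider the group scheme $\boldsymbol\mu_b$ over $\bar k$. Its character group is $b^{-1}\mathbb Z/\mathbb Z$, and its étale part is a quotient of $\mathcal I/\mathcal P$. Let it act on $L_r$ by the character $r$, and on $\mathfrak t$ through its étale part. A $\varGamma$-stable orbit is admissible exactly when it is a fixed point of this group *scheme* on $(\mathfrak t\otimes L_r)/W$.

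The actions on $\mathfrak t$ given by $M$ and by $H$ differ by elements of $W$. So the map
$$(\mathfrak t\otimes L_r)/W_M\longrightarrow(\mathfrak t\otimes L_r)/W$$
is equivariant. It is étale at $X$, because $W_M$ is the stabilizer of $X$. The étale part of $\boldsymbol\mu_b$ fixes the image of $X$ in both quotients. By étaleness, the infinitesimal part fixes one image if and only if it fixes the other.

When both are fixed, the two cotangent spaces are isomorphic representations of $\boldsymbol\mu_b$. Their weights are the numbers $\epsilon_i-d_ir$ modulo $\mathbb Z$, so $\sum_i\{\epsilon_i-d_ir\}$ is the same for $M$ and $H$. It remains to recall that $\sum_i d_i=\frac12(\dim H+\dim T)$. ∎

**2.4.** The wild parameters of a tame torus $S$ form the group $\operatorname{Hom}(\mathcal P,S)^\varGamma$.

**Lemma.**

1. *The leading terms of wild parameters of $S$ are exactly the admissible elements. At level $r$, each carries mass $q^{A_S(r)}$.*
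2. *Let $S_1\to S_2$ be a surjection of tame tori, whose kernel has component group of order prime to $p$. Every wild parameter of $S_2$ lifts to one of $S_1$ of the same depth.*

*Proof.* The depth filtration of $\operatorname{Hom}(\mathcal P,S)$ has graded pieces $X_*(S)\otimes L_s$, for positive $s\in\mathbb Z_{(p)}$. Taking invariants under $\mathcal I/\mathcal P$ is exact, and leaves only finitely many non-zero pieces in bounded depth. On each of them, $\mathrm{Fr}-1$ is surjective by Lang's theorem. So the graded pieces of $\operatorname{Hom}(\mathcal P,S)^\varGamma$ are the groups $(X_*(S)\otimes L_s)^\varGamma$. These have order $q^{N_S(s)}$, and (2.2.1) gives (1).

In (2), the map $X_*(S_1)\otimes\bar k\to X_*(S_2)\otimes\bar k$ is surjective. Hence so is the map on each graded piece. ∎

## 3. The measure of a wild parameter

In this section, $H$ is any tame group and there is no condition on $p$.

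**3.1.** Let $\varphi:\mathcal W\times\mathrm{SL}_2(\mathbb C)\to H\rtimes\mathcal W$ be a bounded parameter. Let $a(\varphi)$ be the Artin exponent of $\operatorname{Ad}\circ\varphi$. Write $\mathfrak h^{\varphi(\mathcal I)}=\bigoplus_{j\ge0}\mathfrak c_j\otimes\operatorname{Sym}^j\mathbb C^2$.

Fix the restriction of $\varphi$ to $\mathcal I\times\mathrm{SL}_2(\mathbb C)$. Up to conjugacy, the value $g$ of $\varphi$ on a Frobenius element then runs through a coset of a maximal compact subgroup of the centralizer of this restriction. Let $dg$ be the invariant probability measure on that coset, and put
$$d\mu_H=q^{a(\varphi)/2}\,\frac{\prod_{j>0}\det(1-q^{-j/2}g\mid\mathfrak c_j)}{\prod_{j\ge0}\det(1-q^{-1-j/2}g\mid\mathfrak c_j)}\,dg.\tag{3.1.1}$$

The density here is $|\gamma(0,\operatorname{Ad}\circ\varphi)|$ with the factor $j=0$ of the numerator left out. Weyl's integration formula restores the non-vanishing part of that factor and introduces the order of the component group. Thus $\mu_H$ is the measure that [12], Conjectures 1.4 and 1.5, assigns to the generic members of tempered $L$-packets.

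**3.2.** We first sum over the restriction to $\mathrm{SL}_2(\mathbb C)$. Fix an extension of a wild parameter $\phi$ to $\mathcal I$, given by $s\in\mathcal E$. Let $C$ be its centralizer and $\mathfrak c=\operatorname{Lie}C$. Assume that it extends further to $\mathcal W$, so that the possible values of Frobenius form a coset $Cf$. Put
$$J(s)=\int\det(1-q^{-1}g\mid\mathfrak c)^{-1}\,dg,$$
the integral being over a compact form of $Cf$.

**Lemma.** *The parameters with this restriction to $\mathcal I$ have total measure*
$$q^{(\dim H+\operatorname{sw}(\phi)-\operatorname{rk}(\phi))/2}J(s).$$

*Proof.* We stratify the nilpotent cone $\mathcal N$ of $\mathfrak c$, in the manner of [15]. Write $\rho=\operatorname{rk}(\phi)$. Let the group generated by $C$ and $f$ act on $\mathfrak c$ by conjugation, and let $\mathbb C^\times$ act by scaling. Take the local cohomology $H^*_{\mathcal N}(\mathfrak c,\mathcal O)$, twisted by the character $\det(\operatorname{Ad}\mid\mathfrak c)^{-1}$ of the first group. We compute the alternating trace of $(f,q^{-1})$ on its $C$-invariants in two ways.

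The cone $\mathcal N$ is the inverse image of the origin in the affine space $\mathfrak c/\!/C^\circ$. That space has dimension $\rho$, and its weights sum to $(\dim\mathfrak c+\rho)/2$. An element of $Cf$ has the same determinant on its tangent space as on $\mathfrak c$, as one sees from a Kostant section. The trace is therefore
$$(-1)^\rho q^{-(\dim\mathfrak c+\rho)/2}J(s).$$

Now filter $\mathcal N$ by its $C$-orbits. Only the $f$-stable orbits $O$ contribute. The local cohomology sheaf along $O$ sits in degree $\operatorname{codim}O\equiv\rho\pmod 2$. Its graded pieces are $\det\nu\otimes\operatorname{Sym}^i\nu$, where $\nu$ is the normal bundle. Their invariant cohomology is the cohomology of the stabilizer of a point of $O$, and only finitely many $i$ contribute to each $\mathbb C^\times$-weight.

Choose an $\mathfrak{sl}_2$-triple through that point, and correct the scaling by the associated cocharacter so that it fixes the point. With $g$ and $\mathfrak c_j$ as in 3.1, the action on $\nu=\bigoplus_{j\ge0}\mathfrak c_j$ is by $q^{-1-j/2}g$. The action on the dual $\bigoplus_{j>0}\mathfrak c_j$ of the nilradical of the stabilizer is by $q^{-j/2}g$. Also,
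$$\sum_j(1+j/2)\dim\mathfrak c_j=\dim\mathfrak c-\tfrac12\dim O.$$
So $O$ contributes $(-1)^\rho q^{-\dim\mathfrak c+\dim O/2}$ times the integral of the quotient of determinants in (3.1.1).

Since $a(\varphi)=\operatorname{sw}(\phi)+\dim H-\dim\mathfrak c+\dim O$, comparison of the two computations gives the lemma. ∎

**3.3.** We now sum over $s$.

**Proposition.** *Every wild parameter $\phi$ extends to $\mathcal W$. The bounded parameters that extend it have total measure $q^{\dim H/2}m(\phi)$.*

*Proof.* Extensions of $\phi$ to $\mathcal W$ are given by pairs $(s,f)$ in $\mathcal E$, lying above $(\sigma,\mathrm{Fr})$, with $s$ semisimple and $fsf^{-1}=s^q$. The relation itself forces the splitting to be continuous. By 3.2 Lemma, we have to show that
$$\sum_sJ(s)=q^{\operatorname{rk}(\phi)},\tag{3.3.1}$$
the sum being over the $Z$-classes of those $s$ that occur.

As in 2.1, we may fix the coset $Z^\circ s$. By the Frattini argument, the cosets $Z^\circ f$ that satisfy the relation modulo $Z^\circ$ form a torsor under the centralizer of $Z^\circ s$ in $\pi_0(Z)$. The sum (3.3.1) is the mean, over these cosets, of the same sum formed with $Z^\circ$ in place of $Z$. So we may take $Z$ to be connected.

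Choose a Borel pair $(B_Z,S)$ of $Z$, and elements $s_0$, $f_0$ above $\sigma$, $\mathrm{Fr}$ that normalize it. Let $\theta$ be conjugation by $s_0$. Let $\varOmega$ be the group of $\theta$-fixed points in the Weyl group of $Z$, and put $\mathfrak a=\operatorname{Lie}S^\theta$. The semisimple classes in $Zs_0$ correspond to the $\varOmega$-orbits on $Ss_0/(1-\theta)S$, and likewise for $s_0^q$. For $s\in Ss_0$, the algebra $\mathfrak a$ is a Cartan subalgebra of the centralizer of $s$.

Thus $s$ occurs exactly when
$$wf_0(s)\equiv s^q\pmod{(1-\theta)S}\tag{3.3.2}$$
for some $w\in\varOmega$. These $w$ form a coset of the stabilizer of $s$. By Chevalley's restriction theorem and Molien's formula, $J(s)$ is the mean of $\det(1-q^{-1}wf_0\mid\mathfrak a)^{-1}$ over this coset.

For fixed $w$, the solutions of (3.3.2) form a fibre of the isogeny $q-wf_0$ of the torus $S/(1-\theta)S$. Therefore
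$$\sum_sJ(s)=\frac1{|\varOmega|}\sum_{w\in\varOmega}\frac{\det(q-wf_0\mid\mathfrak a)}{\det(1-q^{-1}wf_0\mid\mathfrak a)}=q^{\dim\mathfrak a},$$
which is (3.3.1). In particular, the sum is not empty. ∎

## 4. Generic representations of bounded depth

In this section, $G$ is the group of $F$-points of a split reductive group, and $p$ is arbitrary. The subgroups we use are variants of those of Rodier [21] and Raskin [19].

**4.1.** Let $\mathfrak o$ be the ring of integers of $F$ and $\mathfrak p$ its maximal ideal. Fix opposite Borel subgroups $B$, $\bar B$ and Chevalley root homomorphisms $u_\alpha$. Let $N$ be the unipotent radical of $B$. Take a character $\psi$ of $F$ that is trivial on $\mathfrak p$ but not on $\mathfrak o$. Through the simple roots, it defines a character $\psi$ of $N$. The word "generic" refers to this character.

For a point $y$ of the reduced building, let $G_{y,r}\supset G_{y,r+}$ be the Moy–Prasad groups [18]. If $y$ lies in the standard apartment $\mathcal A$, then $u_\alpha(a)\in G_{y,r+}$ exactly when $v(a)+\alpha(y)>r$.

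Fix $r\ge0$, and let $x\in\mathcal A$ be the point at which every simple root takes the value $r$. Let $N_x$ be its stabilizer in $N$, and put
$$K_r=N_xG_{x,r+}=N_x\,(\bar B\cap G_{x,r+}).$$
The character $\psi$ is trivial on $N\cap G_{x,r+}$. So it extends from $N_x$ to a character of $K_r$ trivial on $G_{x,r+}$. Let $\mathbf e$ be the idempotent that projects onto $(K_r,\psi)$-eigenvectors.

**Proposition.** *Let $(\pi,V)$ be an irreducible smooth representation of $G$. The space $\mathbf eV$ has dimension one if $\pi$ is generic of depth at most $r$, and is zero otherwise.*

*Proof.* If $\mathbf eV\ne0$, the depth is at most $r$, so we assume this to be the case. By uniqueness of Whittaker functionals, it is enough to show that the map from $\mathbf eV$ to the space of coinvariants $V_{N,\psi}$ is bijective. Let $\mathbf e_y$ be the idempotent of $G_{y,r+}$.

The space $V$ is spanned by the $\mathbf e_yV$, and the building is $N\mathcal A$. So $V_{N,\psi}$ is spanned by the images of vectors $\xi\in\mathbf e_yV$ with $y\in\mathcal A$. Such an image is zero unless $\psi$ is trivial on $N\cap G_{y,r+}$, that is, unless $\alpha(y)\le r$ for all simple $\alpha$. In that case $\bar B\cap G_{x,r+}\subset G_{y,r+}$, so $\mathbf e\xi$ has the same image as $\xi$. This proves surjectivity.

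We next show that
$$\mathbf e\,n\,\mathbf e=0,\qquad n\in N\smallsetminus N_x.\tag{4.1.1}$$
Let $y\neq x$ be a point of the segment $[x,nx]$ close to $x$. Then $y=n'y_0$, with $n'\in N_x$ and $y_0\in\mathcal A$, $y_0\ne x$.

The sum of the positive roots extends from $\mathcal A$ to an $N$-invariant function on the building. It is concave, being a negative multiple of a Busemann function, and it takes the same value at $x$ and $nx$. Its value at $y_0$ is therefore at least its value at $x$. Since $y_0\ne x$, some simple root has $\alpha(y_0)>r$.

The group $n'u_\alpha(\mathfrak o)n'^{-1}$ then lies in $N_x\cap G_{y,r+}$, and $\psi$ is not trivial on it. Hence $\mathbf e\mathbf e_y=0$. On the other hand, $G_{y,r+}\subset G_{x,r+}G_{nx,r+}$, as one sees root by root in an apartment containing the segment (compare [17]). So
$$\mathbf e\mathbf e_{nx}=\mathbf e\mathbf e_x\mathbf e_y\mathbf e_{nx}=0,$$
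and (4.1.1) follows.

If $\xi\in\mathbf eV$ has image zero, then $\int_{N'}\psi(n)^{-1}\pi(n)\xi\,dn=0$ for some compact open subgroup $N'\supset N_x$ of $N$. Applying $\mathbf e$ and using (4.1.1), we get $\xi=0$. ∎

**4.2.** As in [12], normalize Haar measure so that $G(\mathfrak o)$ has volume $q^{-\dim G}|G(k)|$.

**Corollary.** *The generic tempered representations of depth at most $r$ have Plancherel measure $q^{\dim B+\sum_i\lfloor d_ir\rfloor}$.*

*Proof.* By the Plancherel formula, the measure is $\mathbf e(1)=1/\operatorname{vol}K_r$. We have $\operatorname{vol}K_0=q^{-\dim B}$. If $G$ has rank $\ell$, then
$$\log_q\frac{\operatorname{vol}K_0}{\operatorname{vol}K_r}=\ell\lfloor r\rfloor+\sum_{\alpha>0}\big(\lfloor(1+\operatorname{ht}\alpha)r\rfloor-\lfloor r\operatorname{ht}\alpha\rfloor\big).$$
The number of roots of height $h\ge1$ is $\#\{i:d_i>h\}$, so this telescopes to $\sum_i\lfloor d_ir\rfloor$. ∎

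## 5. Certain classical groups

In this section, $F$ has characteristic zero.

**5.1.** We consider three cases. In each, we specify a tame group $H$, a field $E$, and a subgroup $R$ of $G=\mathrm{GL}_n(E)$ with a character $\chi$.

**(L)** Here $H=\mathrm{GL}_n$ with trivial action, $E=F$ and $R=\{1\}$. Put $E_h=F$ for all $h\in\mathbb Z$.

**(U)** Here $p$ is odd, $E/F$ is quadratic, and $H=\mathrm{GL}_n$ is the dual group of a unitary group for $E/F$. Let $E_h$ be the $(-1)^h$-eigenspace of the non-trivial automorphism of $E/F$. Put $R=\{g:g_{ij}\in E_{j-i}\}$ and $\chi=1$. The group $R$ is a diagonal conjugate of $\mathrm{GL}_n(F)$.

**(S)** Here $n$ is even, $H=\mathrm{Sp}_n$ and $E=F$. Let $R$ be the Shalika subgroup, realized as the group of invertible matrices built from blocks $\left(\begin{smallmatrix}a_{ij}&b_{ij}\\0&a_{ij}\end{smallmatrix}\right)$. Put $\chi=\psi(\operatorname{tr}a^{-1}b)$.

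A bounded parameter $\varphi$ for $H$ gives an $n$-dimensional parameter over $E$, and hence a tempered representation $\pi_\varphi$ of $G$. This representation is generic. We measure depth on $G$ by the valuation $v$, so that $\pi_\varphi$ and $\varphi$ have the same depth. We apply section 4 to $G$, using the character $\psi\circ\operatorname{Tr}_{E/F}$.

Let $Q$ be the mirabolic subgroup of $G$. Give the Whittaker model of $\pi_\varphi$ its invariant norm $\|\xi\|^2=\int_{N\backslash Q}|\xi|^2$. In cases (U) and (S), put
$$\lambda(\xi)=\int_{N\cap R\backslash Q\cap R}\xi(h)\chi(h)^{-1}dh.$$

We quote the following explicit Plancherel formulas. Case (L) comes from the work of Shahidi and Silberger–Zink, and is recalled in [1], §2.13. Case (U) is the main theorem of [1], and case (S) is the Plancherel formula for the Shalika model in [8].

**Theorem.** *Let $f\in C_c^\infty(G)$. In case* (L),
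$$f(1)=\int\operatorname{tr}\pi_\varphi(f)\,d\mu_H(\varphi).\tag{5.1.1}$$
*In cases* (U) *and* (S), *there is a constant $\kappa>0$, independent of $f$, such that*
$$\int_Rf(h)\chi(h)\,dh=\kappa\int\sum_\xi\lambda(\pi_\varphi(f)\xi)\,\overline{\lambda(\xi)}\;d\mu_H(\varphi),\tag{5.1.2}$$
*where $\xi$ runs through an orthonormal basis of the Whittaker model.*

In case (U) with $n$ even, $\pi_\varphi$ has to be twisted by a fixed character of $E^\times$ that extends the quadratic character of $E/F$. We choose that character to be tame, so that it has no effect on what follows.

**5.2. Proposition.** *In each of the three cases, the wild parameters of depth at most $r>0$ have total mass $q^{A_H(r)+N_H(r)}$.*

For $\mathrm{Sp}_n$ with $p=2$, the numbers $A_H$ and $N_H$ are defined by the formulas of 2.2, with all $\epsilon_i=0$.

*Proof.* Let $\mu(r)$ be the measure of the set of parameters of depth at most $r$. The trivial wild parameter has mass $q^{\dim T^{\mathcal I}/2}$. By 3.3 Proposition and (2.2.1), we have to prove that
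$$\log_q\big(\mu(r)/\mu(0)\big)=\sum_{0<s\le r}N_H(s).\tag{5.2.1}$$
Case (L) follows from 4.2 Corollary and (5.1.1), so we consider the other two.

Let $\xi$ be a non-zero $(K_r,\psi)$-eigenvector in a Whittaker model. We claim that its restriction to $Q$ is supported on $N(Q\cap K_r)$. Let $g\in\mathrm{GL}_j(E)\subset G$, with $j<n$ and $\xi(g)\ne0$. Equivariance under the $(j{+}1)$-th column of $N_x$ gives
$$v(g_{ji}-\delta_{ji})>(j+1-i)r,\qquad i\le j.$$
So the last row of $g$ is that of an element of $\mathrm{GL}_j(E)\cap\bar B\cap K_r$. The claim follows by descending induction on $j$.

The ratio $|\lambda(\xi)|^2/\|\xi\|^2$ is therefore independent of the representation. We have $R\cap N\bar B=(R\cap N)(R\cap\bar B)$, and $\chi=\psi$ on $R\cap K_r$. Taking $f=\mathbf e$ in (5.1.2), and using 4.1 Proposition, we get
$$\kappa\,\mu(r)=\frac{\operatorname{vol}(R\cap K_r)}{\operatorname{vol}K_r}\cdot\frac{\operatorname{vol}(\bar B\cap Q\cap K_r)}{\operatorname{vol}(\bar B\cap Q\cap R\cap K_r)^2}.$$
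The volumes are taken for fixed Haar measures on the evident groups.

Grade matrices by the height $j-i$ of their entries. Let $\mathfrak r_h$ be the part of $\operatorname{Lie}R$ of height $h$, and let $\mathfrak q=\operatorname{Lie}Q$. If $V$ is a product of copies of the spaces $E_h$, write $[V]_s$ for $\log_q$ of the index of $\{v>s\}$ in $\{v>0\}$. The index of $\{v\ge0\}$ in $\{v\ge-s\}$ is the same.

For $h\ge1$, the entries of an element of $K_r-1$ have $v\ge-hr$ in height $h$, and $v>hr$ in height $1-h$. The left side of (5.2.1) is therefore
$$\sum_{h=1}^n\Big([E]+[\mathfrak r_h]-[\mathfrak r_{1-h}]-(n-h)[E]+2[\mathfrak r_{1-h}\cap\mathfrak q]\Big)_{hr}.$$

In case (U), we have
$$\mathfrak r_h=E_h^{\,n-h},\qquad \mathfrak r_{1-h}=E_{h+1}^{\,n-h+1},\qquad \mathfrak r_{1-h}\cap\mathfrak q=E_{h+1}^{\,n-h}.$$
Since $E=E_h\oplus E_{h+1}$, the $h$-th term is $[E_h]_{hr}$. The valuations of the non-zero elements of $E_h$ form the coset $\epsilon_h+\mathbb Z$, where $\epsilon_h$ belongs to the invariant of degree $h$. So this term counts the $s\in(0,r]$ with $hs\equiv\epsilon_h$, as required.

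In case (S), both $\mathfrak r_h$ and $\mathfrak r_{1-h}$ have dimension $\frac n2-\lfloor\frac h2\rfloor$, while $\mathfrak r_{1-h}\cap\mathfrak q$ has dimension $\frac n2-\lceil\frac h2\rceil$. The $h$-th term is $\lfloor hr\rfloor$ for even $h$, and zero for odd $h$. The degrees of $\mathrm{Sp}_n$ are $2,4,\dots,n$, so (5.2.1) holds. ∎

**5.3.** In the first two cases, we need a finer statement.

**Proposition.** *In cases* (L) *and* (U), *the leading terms that occur at level $r$ are exactly the admissible ones. Each carries mass $q^{A_H(r)}$. For a given leading term $X$, this mass is equally distributed, by $\phi\mapsto\det\phi$, over the wild parameters of $D$ with leading term $\operatorname{tr}X$.*

*Proof.* Let $\phi$ have leading term $X=(X_1,\dots,X_n)$. The isotypic space of a non-zero $X_i$ is a representation of pure slope $r$ of the Weil group of a tame extension of $F$. Its Swan exponent is an integer. So its dimension is divisible by the $p$-part $p^a$ of the denominator of $r$. The elementary symmetric functions of $X$ therefore vanish in all degrees not divisible by $p^a$. Thus $X$ is admissible.

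We turn to the corresponding invariant of a representation $\pi$ of $G$ of depth at most $r$. A character of $G_{x,r}/G_{x,r+}$ has the form $1+u\mapsto\psi(\operatorname{Tr}_{E/F}\operatorname{tr}Yu)$, where $Y$ is a matrix with $E$-rational entries $Y_{ij}\in L_{(j-i+1)r}$. We denote the character by $Y$ as well. Its characteristic polynomial $c(Y)$ has coefficients $c_h(Y)\in L_{hr}$.

Any two such characters occurring in $\pi$ intertwine, so they have the same polynomial $c(\pi)$. It is the product of the corresponding polynomials of the cuspidal support of $\pi$ [18].

**Lemma.** *Two parameters $\varphi,\varphi'$ of depth at most $r$ have the same leading term if and only if $c(\pi_\varphi)=c(\pi_{\varphi'})$.*

*Proof.* Cuspidal factors of depth less than $r$ contribute trivially to both invariants. For a cuspidal factor of depth $r$, the roots of $c$ form a multiple of a single Galois orbit. The same is true of the characters of $\mathcal I^r$ in its parameter.

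Two such factors give the same orbit of roots if and only if they give the same orbit of characters. This is the Higher Ramification Theorem of [3], applied at the common depth $r$, which is fixed by the Herbrand function. So each invariant records the total dimension of the cuspidal factors in the same equivalence classes. ∎

Let $\mathcal Y$ be the set of characters $Y$ that agree with $\psi$ on $N\cap G_{x,r}$. These are the matrices with $Y_{i+1,i}=1$ and zeros further below the diagonal. Decompose $\mathbf e=\sum_c\mathbf e_c$ according to the characteristic polynomial. Thus $\pi(\mathbf e_c)$ is $\pi(\mathbf e)$ if $c(\pi)=c$, and is zero otherwise. The function $\mathbf e_c$ is supported on $N_x(\bar B\cap G_{x,r})$, where it is given by
$$\mathbf e_c(ub)=\mathbf e(u)\,|\mathcal Y|^{-1}\sum_{Y\in\mathcal Y,\ c(Y)=c}Y(b)^{-1}.$$

Let $U$ be the group of principal units of $E$, and let $\omega_\varphi$ be the central character of $\pi_\varphi$. Apply 5.1 Theorem to the translate of $\mathbf e_c$ by $z\in U$. The ratio $|\lambda(\xi)|^2/\|\xi\|^2$ being constant, we get
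$$\frac1{\mu(r)}\int_{c(\pi_\varphi)=c}\omega_\varphi(z)\,d\mu_H(\varphi)=\frac{\int_R\mathbf e_c(z^{-1}h)\,dh}{\int_R\mathbf e(h)\,dh}.\tag{5.3.1}$$

Take $z=1$. Integration over $R$ retains the $Y\in\mathcal Y$ that are trivial on $R\cap\bar B\cap G_{x,r}$. These are the ones for which $Y_{ij}$ is represented in $E_{j-i+1}$. The right side of (5.3.1) is the proportion of them with $c(Y)=c$.

For such $Y$, the coefficient $c_h(Y)$ is represented in $E_h$. It equals $\pm Y_{1h}$ plus a polynomial in the entries of the other rows and the $Y_{1j}$ with $j<h$. Hence $c(Y)$ is equally distributed over a set of $q^{N_H(r)}$ values. By the lemma, $q^{N_H(r)}$ leading terms occur, all with the same mass. By 2.2 Lemma, they exhaust the admissible orbits. By 5.2 Proposition, the common mass is $q^{A_H(r)}$.

Finally, let $U'=(U\cap R)(U\cap G_{x,r})$. The restriction of $\omega_\varphi$ to $U'$ is determined by $c$. If $z\notin U'$, inspection of the diagonal entries in the $N\bar B$-decomposition shows that $z^{-1}R$ misses the support of $\mathbf e_c$. So (5.3.1) vanishes.

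Thus $\omega_\varphi|_U$, which corresponds to $\det\phi$, is equally distributed over $(U:U')$ characters. By 2.4 Lemma, $(U:U')$ is also the number of wild parameters of $D$ with leading term $\operatorname{tr}X$. ∎

## 6. Proof of the main theorem

**6.1.** We extend 5.3 Proposition to tame groups.

**Theorem.** *Let $F$ have characteristic zero. Let $H$ be a tame group, and suppose that $p$ is odd and not a torsion prime for $H$. Let $r>0$ be rational.*

1. *The leading terms that occur at level $r$ are exactly the admissible ones, and each carries mass $q^{A_H(r)}$.*
2. *For admissible $X$, this mass is equally distributed over the wild parameters $\delta$ of $D$ whose leading term is the image of $X$.*

*Proof.* Let $m(X,\delta)$ be the mass of the wild parameters with leading term $X$ and image $\delta$. We have $A_H=A_{H'}+A_D$. By 2.4 Lemma, the theorem says that, for compatible $X$ and $\delta$,
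$$m(X,\delta)=\begin{cases}q^{A_{H'}(r)+\dim D^{\mathcal I}/2}&\text{if $X$ is admissible,}\\0&\text{otherwise.}\end{cases}\tag{6.1.1}$$
We argue by induction on $\dim H'$. The case of a torus is 2.4 Lemma. We may assume that the orbit of $X$ is $\varGamma$-stable.

Suppose first that $X$ is not central. The theorem holds for its centralizer $M$, so part (1) follows from 2.3 Proposition. The kernel of $M/M'\to D$ is the image of the torus $T\cap H'$, and hence is connected. By 2.4 Lemma, the wild parameters of $M/M'$ with the prescribed leading term map onto those of $D$, with fibres of equal size. Part (2) follows.

Suppose next that $H$ is semisimple, with centre of order prime to $p$. At every level, the only central leading term is $0$. The case just treated shows that the parameters of depth exactly $s>0$ have mass $(q^{N_H(s)}-1)q^{A_H(s)}$. By (2.2.1), those of depth less than $r$ have mass
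$$q^{\dim T^{\mathcal I}/2}+\sum_{0<s<r}(q^{N_H(s)}-1)q^{A_H(s)}=q^{A_H(r)}.$$
The theorem therefore holds for such $H$.

Now let $H$ be general. An isogeny of degree prime to $p$ changes none of the data, so we may take $H'$ to be simply connected. Since $p$ is odd and not a torsion prime,
$$H'=H''\times\prod_j\mathrm{SL}_{n_j},$$
where $p$ divides each $n_j$ and the centre of $H''$ has order prime to $p$. Put $H_1=H''\times\prod_j\mathrm{GL}_{n_j}$, extending the action of $\varGamma$ in the standard way.

The theorem holds for $H_1$. It is compatible with products, and we have just proved it for $H''$. A $\varGamma$-orbit of factors $\mathrm{GL}_{n_j}$ is induced from a group of type (L) or (U) over a tame extension $F_1/F$. Projection to one factor identifies the wild parameters and their leading terms. It preserves masses, when those over $F_1$ are formed with the residue field of $F_1$, and it multiplies levels by $e(F_1|F)$. It also preserves admissibility and, by (2.2.1), the quantity $q^{A(r)}$. So 5.3 Proposition applies.

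It remains to pass from $H_1$ to $H$. Both are subgroups of the tame group
$$H_2=\big(H_1\times Z(H)\big)/Z(H'),$$
and all three have derived group $H'$.

Let $H_0$ be either $H$ or $H_1$, and let $\delta$ take its values in $H_0/H'$. We claim that (6.1.1) for $H_0$ and for $H_2$ are equivalent. The wild parameters with image $\delta$ are the same for both groups, and their masses change by the same factor as the right side of (6.1.1).

Admissibility is also the same. The space $\mathfrak t$ of $H_0$ is cut out, in that of $H_2$, by linear invariants. These may be included among the basic invariants of $H_2$. The others restrict to a system of parameters having the degrees of $H_0$, and so generate its invariants. This proves the claim.

Let $\delta$ now be any wild parameter of $H_2/H'$ of depth at most $r$. The surjection $Z(H_2)^\circ\to H_2/H_1$ satisfies the hypothesis of 2.4 Lemma (2), because $\pi_0Z(H_1)$ has order prime to $p$. The image of $\delta$ in $H_2/H_1$ therefore lifts to a wild parameter $\eta$ of $Z(H_2)^\circ$, of depth at most $r$.

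Twisting by $\eta^{-1}$ moves $\delta$ into $H_1/H'$ and preserves masses. It preserves admissibility as well: if $r\in\mathbb Z_{(p)}$, admissibility only means stability, and otherwise the leading term of $\eta$ is zero. So (6.1.1) for $H_1$ implies it for $H_2$, and hence for $H$. ∎

**6.2.** We prove the Mass Formula. Let $H$ be semisimple, with trivial action of $\varGamma$. Then $m(\phi)=q^{e(\phi)+\ell/2}$ and
$$A_H(r)+N_H(r)=\tfrac\ell2+\sum_i\lfloor d_ir\rfloor.$$
The case $r=0$ is trivial. Depths are rational, so it is enough to take $r>0$ rational. We have to show that the wild parameters of depth at most $r$ have mass $q^{A_H(r)+N_H(r)}$.

Suppose that $F$ has characteristic zero. If $p$ is odd, the assertion follows from 6.1 Theorem and 2.2 Lemma.

If $p=2$ then, after an isogeny of odd degree, $H$ is a product of groups $\mathrm{Sp}_n$ and $\mathrm{SL}_n$. The first kind is covered by 5.2 Proposition. The wild parameters of $\mathrm{SL}_n$ are those of $\mathrm{GL}_n$ with trivial determinant. By 5.3 Proposition, they fall into $q^{N_{\mathrm{SL}_n}(r)}$ classes, one for each admissible orbit of trace zero, and each class has mass $q^{A_{\mathrm{SL}_n}(r)}$.

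Suppose that $F$ has characteristic $p$, and take an integer $b>r$. By Deligne's theorem [6a], there is a local field of characteristic zero, with residue field $k$, that has the same quotient $\mathcal W/\mathcal I^b$ with the same ramification filtration. The left side of (1.1.1) depends only on $q$ and this filtered group. This completes the proof of the Mass Formula. ∎

By 3.3 Proposition, the right side of (1.1.2) is
$$q^{(\dim H+\ell)/2}\sum_{\operatorname{depth}(\phi)\le r}q^{e(\phi)}=q^{\dim B+\sum_i\lfloor d_ir\rfloor}.$$
By 4.2 Corollary, so is the left side. This proves the Numerical Correspondence. ∎

**6.3.** We finish with examples of failure at torsion primes. Parameters of this kind appear in [10].

Let $A\subset H$ be an elementary abelian $p$-subgroup. Suppose that an element of its normalizer acts on it irreducibly, with order $b>1$ prime to $p$. Choose $F$ so that $b$ divides $q-1$, and let $E/F$ be totally ramified of degree $b$. Then $A$ is an equivariant quotient of $U^1_E/U^2_E$. Class field theory gives a wild parameter with image $A$ and depth $1/b$. If $b$ divides none of the $d_i$, the left side of (1.1.1) jumps at $r=1/b$ and the right side does not.

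This happens in the following cases. For the exceptional groups, see [9].

| $H$ | $p$ | $b$ |
|---|---|---|
| $\mathrm{PGL}_p$ | $p$ | $p+1$ |
| $\mathrm{SO}_{2n+1}$ | $2$ | $2n+1$ |
| $G_2,\ F_4,\ E_6$ | $2$ | $7$ |
| $F_4,\ E_6,\ E_7,\ E_8$ | $3$ | $13$ |
| $E_8$ | $2$ or $5$ | $31$ |

Sections 3 and 4 hold for every $p$, so (1.1.2) also fails in these cases. For these groups and fields, no bijection between generic tempered representations and bounded parameters can both preserve depth and carry $\mu_G$ to $\mu_H$.

## References

[1] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, Invent. Math. **225** (2021), 159–297.

[2] M. Bhargava, *Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants*, Int. Math. Res. Not. (2007).

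[3] C.J. Bushnell and G. Henniart, *Higher ramification and the local Langlands correspondence*, Ann. of Math. (2) **185** (2017), 919–955.

[4] C.J. Bushnell and G. Henniart, *Tame multiplicity and conductor for local Galois representations*, Tunisian J. Math. **2** (2020), 337–357.

[5] S. Cotner and T. Feng, *Local Langlands functoriality for Yu's supercuspidals I, II*, arXiv:2609.16381, arXiv:2609.16387.

[6a] P. Deligne, *Les corps locaux de caractéristique $p$, limites de corps locaux de caractéristique $0$*, in Représentations des groupes réductifs sur un corps local, Hermann, Paris, 1984, 119–157.

[6b] M. Demazure, *Invariants symétriques entiers des groupes de Weyl et torsion*, Invent. Math. **21** (1973), 287–301.

[7] P. Deligne and G. Henniart, *Sur la variation, par torsion, des constantes locales d'équations fonctionnelles de fonctions $L$*, Invent. Math. **64** (1981), 89–118.

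[8] N. Duhamel, *Formule de Plancherel sur $GL_n\times GL_n\backslash GL_{2n}$*, arXiv:1912.08497.

[9] R.L. Griess, *Elementary abelian $p$-subgroups of algebraic groups*, Geom. Dedicata **39** (1991), 253–305.

[10] B.H. Gross and M. Reeder, *Arithmetic invariants of discrete Langlands parameters*, Duke Math. J. **154** (2010), 431–508.

[11] G. Henniart, *La conjecture de Langlands locale numérique pour $\mathrm{GL}(n)$*, Ann. Sci. École Norm. Sup. (4) **21** (1988), 497–544.

[12] K. Hiraga, A. Ichino and T. Ikeda, *Formal degrees and adjoint $\gamma$-factors*, J. Amer. Math. Soc. **21** (2008), 283–304; correction, 1211–1213.

[13] S. Jackowski, J. McClure and B. Oliver, *Homotopy classification of self-maps of $BG$ via $G$-actions*, Ann. of Math. (2) **135** (1992), 183–270.

[14] T. Kaletha, *Regular supercuspidal representations*, J. Amer. Math. Soc. **32** (2019), 1071–1170.

[15] D. Kazhdan and A. Okounkov, *On the unramified Eisenstein spectrum*, arXiv:2203.03486.

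[16] K.S. Kedlaya, *Mass formulas for local Galois representations*, Int. Math. Res. Not. (2007).

[17] R. Meyer and M. Solleveld, *Resolutions for representations of reductive $p$-adic groups via their buildings*, J. reine angew. Math. **647** (2010), 115–150.

[18] A. Moy and G. Prasad, *Jacquet functors and unrefined minimal $K$-types*, Comment. Math. Helv. **71** (1996), 98–121.

[19] S. Raskin, *$W$-algebras and Whittaker categories*, Selecta Math. (N.S.) **27** (2021).

[20] M. Reeder, *Adjoint Swan conductors I: the essentially tame case*, Int. Math. Res. Not., doi:10.1093/imrn/rnw301.

[21] F. Rodier, *Modèle de Whittaker et caractères de représentations*, Lecture Notes in Math. **466**, Springer, 1975, 151–171.

[22] J.-P. Serre, *Une « formule de masse » pour les extensions totalement ramifiées de degré donné d'un corps local*, C. R. Acad. Sci. Paris **286** (1978), A1031–A1036.

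[23] T.A. Springer, *Regular elements of finite reflection groups*, Invent. Math. **25** (1974), 159–198.

[24] R. Steinberg, *Torsion in reductive groups*, Adv. Math. **15** (1975), 63–92.
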